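# Positive Lyapunov exponents and localization at arbitrary coupling for high-dimensional skew-shifts

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a nonconstant real trigonometric polynomial, for example $2\lambda\cos2\pi y$ with $\lambda>0$ arbitrarily small. We prove that the Schrödinger operator generated by $f$ and the skew-shift on $\mathbb T^d$, $d\ge d_0(f)$, has positive Lyapunov exponent at every energy and is Anderson localized for almost every phase. The frequency is arbitrary. For the cosine with $\lambda>1$ one can take $d_0=2$. For every $d\ge2$ and every Diophantine frequency, the Lyapunov exponent is continuous, and its positivity implies localization. The proofs use Krüger's fast variable in place of the equidistribution of the leading phase.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$, and let $f$ be a real trigonometric polynomial of degree $D\ge1$. On $\ell^2(\mathbb Z)$ consider
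$$(H\psi)(n)=\psi(n+1)+\psi(n-1)+V(n)\psi(n).$$
The skew-shift potential is
$$V(n)=f\big((T^nx)_d\big),\qquad Tx=(x_1+\alpha,\;x_2+x_1,\;\dots,\;x_d+x_{d-1}),\quad x\in\mathbb T^d. \tag{1.1}$$
Put
$$A_n=\begin{pmatrix}E-V(n)&-1\\1&0\end{pmatrix},\qquad L_n(E)=\frac1n\int\log\|A_{n-1}\cdots A_0\|\,dx,$$
and let $L=L_{d,\alpha}=\inf_nL_n=\lim_n L_n$ be the Lyapunov exponent. Let $L_{*,n}$ and $L_*$ be the same quantities for the Anderson model $V(n)=f(\omega_n)$, with $\omega_n$ independent and uniform. By the theorems of Furstenberg and Furstenberg–Kifer, $L_*$ is positive and continuous on $\mathbb R$ (see [Bu]). *Localization* means pure point spectrum with exponentially decaying eigenfunctions.

For $f=2\lambda\cos2\pi y$, the skew-shift is conjectured to behave like the Anderson model: positive exponent at all energies, and localization, for every $\lambda>0$ [B2, Ch. 15], [HLS].

### Previous results

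* Herman [He] proved $L\ge\log\lambda$. This gives nothing for $\lambda\le1$.
* Large deviation estimates, continuity of $L$, and localization after excluding frequencies are known at **large** coupling, starting with Bourgain, Goldstein and Schlag [BGS]. See [B2, SY, T, WPP] for extensions. Han, Lemm and Schlag [HLS] give a conditional positivity criterion for $\lambda\le1$, and note that no a priori large deviation estimate is known.
* At small coupling and $d=2$, Bourgain [B1] found some point spectrum for a small set of frequencies.
* At small coupling and large $d$, Krüger [K2] proved positivity on $\delta\le|E|\le2-\delta$ **outside a set of energies of small measure**. He removed the exceptional set for the sawtooth function, and predicted that this is possible for analytic $f$.
* Some special models are better understood. Krüger [K3] gave a particular sampling function with positive exponent in the spectrum at small coupling. Shi and Wen [SW] proved localization at all couplings for the unbounded potential $\tan\pi(\theta+n^2\alpha)$ and almost every $(\theta,\alpha)$, using the Cayley transform.

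### New results

**Theorem 1.** *For every nonconstant real trigonometric polynomial $f$,*
$$\lim_{d\to\infty}\ \sup_{\alpha\in\mathbb T}\ \sup_{E\in\mathbb R}|L_{d,\alpha}(E)-L_*(E)|=0 .$$
*There is $d_0(f)$ such that, for all $d\ge d_0$ and all $\alpha$, we have $\inf_EL_{d,\alpha}(E)>0$ and $H$ is localized for almost every $x$.*

The localization statement comes from a result on a more general model. Let $\varphi=(\varphi_n)_{n\in\mathbb Z}$ be an **arbitrary** real sequence, and let
$$V(n)=f(y+\xi_1n+\dots+\xi_kn^k+\varphi_n),\qquad (y,\xi)\in\mathbb T\times\mathbb T^k. \tag{1.2}$$

**Theorem 2.** *There is $k_0(f)$ such that, for all $k\ge k_0$ and all $\varphi$, the operator with potential (1.2) is localized for almost every $(y,\xi)$. If $|\hat f(D)|>1$, one can take $k_0=1$. In particular, the cosine skew-shift is localized for every $\lambda>1$, every $d\ge2$, every $\alpha$, and almost every $x$.*

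For $k=1$ the threshold $\lambda>1$ is sharp, since $\varphi=0$ gives the almost Mathieu operator [J].

**Theorem 3.** *Let $d\ge2$. Suppose $\operatorname{dist}(q\alpha,\mathbb Z)\ge cq^{-\nu}$ for some $c>0$, $\nu\ge1$ and all $q\ge1$.*

*(a) The Lyapunov exponent for the sampling function $\lambda f$ is continuous in $(\lambda,E)\in(0,\infty)\times\mathbb R$.*

*(b) For almost every $x$, $H$ is localized on the open set $\{E:L(E)>0\}$.*

Theorem 3 gives skew-shift analogues of the nonperturbative theorems of Bourgain–Jitomirskaya [BJ] and Bourgain–Goldstein [BG], with no frequencies excluded beyond the Diophantine condition.

Theorem 1 confirms the prediction of [K2] for trigonometric polynomials, with no restriction on the energy. Our $d_0(f)$ is very large at small coupling, and we do not prove positivity for $d=2$, $\lambda\le1$. For Diophantine $\alpha$, Theorem 3 reduces localization in that case to positivity.

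### Method

Krüger [K1] proved that at large coupling the skew-shift spectrum contains intervals. His key observation, adapted from [BG], is that $x$ is a *fast variable* in the phase $y+nx+n(n-1)\alpha$. It decouples distant boxes with no help from the quadratic term. He still needed that term for the large deviation estimates, which he took as input.

We use the fast variable to produce those estimates. It gives a law of large numbers, uniform in $E$ and $\varphi$ (§3). We then make $y$ complex, as in [He, SS, Av]. For large $\operatorname{Im}y$ there is no cancellation in products of transfer matrices. We carry this information down to the real axis in steps of size about $1/\log\log n$ at scale $n$ (§5). Positivity is renewed along the way by raising the degree (§6). Finally, the fast variable eliminates double resonances (§7).

## 2. Preliminaries

We work with (1.2). This covers (1.1), because
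$$(T^nx)_d=\sum_{j<d}\binom njx_{d-j}+\binom nd\alpha .$$
Indeed, take $k=d-1$ and $\varphi_n=\binom nd\alpha$. Passing from monomial to binomial coefficients is a surjective endomorphism of $\mathbb T^d$, so averages and almost-everywhere statements transfer.

Intervals $I=[a,b)$ are intervals of integers. We call $I$ *dyadic* if its length is a power of 2; its position is arbitrary. Its left and right halves are $I'$ and $I''$. Replace $y$ by $z=y+i\eta$ and put
$$A_I=A_{b-1}\cdots A_a,\qquad u_I=\log\|A_I\|\ge0,\qquad \delta_I=u_{I'}+u_{I''}-u_I\ge0 .$$
The function $u_I$ is continuous and subharmonic in $z$.

Fix a compact real interval $\mathcal E$ of energies. Choose $\Theta\ge1$ with $|E-f(y+i\Theta)|\ge3$ for all $E\in\mathcal E$ and $y\in\mathbb T$. Choose $B\geq 1$ with $\|A_n\|\le e^B$ for $E\in\mathcal E$ and $|\eta|\le\Theta+1$.

**Constants never depend on $\varphi$ or on the position of an interval.** In §§3–5 they depend on $f$ and $\mathcal E$ only through $D,B,\Theta$.

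**Lemma 2.1.** *(a) The function $m(\eta)=\int u_I(y+i\eta)\,dy$ is nondecreasing and $2\pi D|I|$-Lipschitz on $[0,\infty)$, and $m(0)\ge|I|\log|\hat f(D)|$.*

*(b) If $|E-V(n)|\ge3$ on $I$, then $u_I\ge|I|\log2$ and $\delta_I\le1$.*

*Proof.* (a) The function $m$ is convex by subharmonicity, and even because $f$ and $E$ are real. As $\eta\to\infty$, it equals $|I|(2\pi D\eta+\log|\hat f(D)|)+o(1)$. All three claims follow.

(b) Let $p_J=\det(E-H_J)$, where $H_J$ is the restriction of $H$ to $J$. This is the upper left entry of $A_J$. Up to sign, the other entries are the determinants with one or both endpoints deleted. By the three-term recursion, deleting an endpoint divides $|p_J|$ by at least 2. Hence
$$2^{|J|}\le|p_J|\le\|A_J\|\le\tfrac54|p_J|,\qquad |p_I|\ge\tfrac34|p_{I'}p_{I''}|.$$
So $\delta_I\le\log(25/12)<1$. ∎

## 3. The fast variable

Let $k\ge1$. For a small $\kappa>0$, let $\ell(n)$ be the largest power of 2 not exceeding $n^\kappa$. A dyadic interval of length $n$ splits into consecutive intervals of length $\ell(n)$, called its *blocks*. Let $\bar u_J(\eta)$ be the average of $u_J(y+i\eta)$ over $y,\xi_1,\dots,\xi_{k-1}$. It still depends on $\xi_k$ and $E$.

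**Lemma 3.1.** *There is $\kappa_0\in(0,\frac12)$ with the following property. Let $\kappa\le\kappa_0$, let $I$ be dyadic of sufficiently large length $n$, and let $\ell=\ell(n)$. Outside a set of $\xi$ of measure at most $1/\ell$,*
$$\Big|\sum_{J\text{ block of }I}\big(u_J(y+i\eta)-\bar u_J(\eta)\big)\Big|\le\frac n\ell\qquad\text{for all }y\in\mathbb T,\ \eta\in[0,\Theta],\ E\in\mathcal E. \tag{3.1}$$

When (3.1) holds, we call $I$ *typical* for $\xi$.

A set has *complexity at most $Q$* if it is a Boolean combination of sign conditions on at most $Q$ real polynomials of degree at most $Q$. We use three standard facts [BPR, Chs. 7, 14], in which $Q\ge2$ and $C$ depends only on the number of variables:

* projections of such a set have complexity at most $Q^C$;
* such a set has at most $Q^C$ connected components;
* the polynomials realize at most $Q^C$ sign vectors.

*Proof.* Write $e(t)=e^{2\pi it}$. Let $a_1,\dots,a_K$ be the left endpoints of the blocks, so $K=n/\ell\ge\ell^{1/\kappa-1}$. Expand
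$$y+\sum_{i=1}^k\xi_i(a+t)^i=\sum_{i=0}^{k-1}\theta_i(a)t^i+\xi_kt^k .$$
For fixed $a$ and $\xi_k$, the map $(y,\xi_1,\dots,\xi_{k-1})\mapsto\theta(a)\in\mathbb T^k$ preserves measure.

Let $U_j(\theta;x,\eta,E)$ be the logarithm of the norm of the transfer matrix for the potential
$$f\Big(i\eta+\sum_{l<k}\theta_lt^l+xt^k+\varphi_{a_j+t}\Big),\qquad0\le t<\ell .$$
For the $j$th block, $u_J=U_j(\theta(a_j);\xi_k,\eta,E)$ and $\bar u_J=\int U_j(\theta;\xi_k,\eta,E)\,d\theta$.

For $p=(x,\eta,E,w)\in\mathbb T\times[0,\Theta]\times\mathcal E\times[0,B\ell]$, let $G_j(p)=\{\theta:U_j>w\}$. We show that, outside a set of $\xi$ of measure $2\ell^{-2}$,
$$\frac1K\sum_j\Big(\mathbf 1_{G_j(p)}(\theta(a_j))-|G_j(p)|\Big)\ge-2\ell^{-2}\qquad\text{for all }y,p. \tag{3.2}$$
The same proof applies to the complements of the $G_j$ and gives the matching upper bound. Setting $x=\xi_k$ and integrating in $w$ then yields (3.1).

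*Inner approximation.* For $A\in SL_2(\mathbb C)$, we have $\|A\|_{HS}^2=2\cosh(2\log\|A\|)$. Use as coordinates the sines and cosines of the angles, together with $e^{\pm2\pi\eta}$, $E$ and $\cosh2w$. Then $\{(\theta,p):\theta\in G_j(p)\}$ has complexity at most $\ell^C$.

Put $G_j^-(p)=\{\theta:\theta+[-h,h]^k\subset G_j(p)\}$. This family also has complexity at most $\ell^C$, uniformly in $h$. It arises by shrinking $G_j$ in one coordinate at a time, and each intermediate set meets each coordinate circle in at most $\ell^C$ arcs. So $|G_j\setminus G_j^-|\le h\ell^C$. Choose $h$ to be a negative power of $\ell$ that makes this at most $\ell^{-2}$.

*A small net.* Let $\mathcal V\subset\{0,1\}^K$ consist of the vectors $(\mathbf 1_{G_j^-(p)}(\vartheta))_{j\le K}$ as $\vartheta$ and $p$ vary. This set does not depend on $\xi$. Let $\beta=h^k\ell^{-4}$, and let $\mathcal N\subset\mathcal V$ be a maximal $\beta$-separated set for the normalized Hamming distance.

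We bound $|\mathcal N|$ by Dudley's argument [Du]. If $|\mathcal N|\geq2$, choose $t=\lceil2\beta^{-1}\log|\mathcal N|\rceil$ indices independently at random. Two given members of $\mathcal N$ agree on all of them with probability at most $|\mathcal N|^{-2}$. So some choice distinguishes all members. Counting sign vectors gives $|\mathcal N|\le(t\ell)^C$. Hence $|\mathcal N|\le\ell^{C_1}$, with $C_1$ independent of $K$.

*Cancellation.* For $m\in\mathbb Z^k\setminus\{0\}$, put
$$F_m(\xi)=\max_{v\in\mathcal V}\Big|\frac1K\sum_jv_j\,e(m\cdot\theta(a_j))\Big| .$$
This does not depend on $y$. The coefficient of $\xi_k$ in $m\cdot\theta(a)$ is $\sum_{i<k}m_i\binom kia^{k-i}$. This is a nonconstant integer polynomial in $a$, so it takes each value at most $k$ times. For fixed $v$, orthogonality in $\xi_k$ therefore bounds the mean square of the normalized sum by $k/K$. If $\kappa_0$ is small enough,
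$$\int F_m\,d\xi\le\beta+(k|\mathcal N|/K)^{1/2}\le2\beta .$$

Let $\chi$ be the product of triangular probability densities supported in $[-h,h]^k$. Then $\hat\chi\ge0$, $\sum_m\hat\chi(m)=h^{-k}$, and $\mathbf 1_{G_j}\ge\chi*\mathbf 1_{G_j^-}$. Also
$$\chi*\mathbf 1_{G_j^-}(\theta)-|G_j^-|=\sum_{m\ne0}\hat\chi(m)\int e(-m\cdot\vartheta)\,\mathbf 1_{G_j^-}(\vartheta)\,e(m\cdot\theta)\,d\vartheta .$$
So the left side of (3.2) is at least $-\ell^{-2}-\sum_{m\ne0}\hat\chi(m)F_m(\xi)$. The last sum has integral at most $2\ell^{-4}$. Markov's inequality proves (3.2). ∎

From now on $\kappa\le\kappa_0$ is fixed.

## 4. Two deterministic lemmas

The first lemma is a version of the splitting lemma of [BGS] that also controls nearby lines.

**Lemma 4.1.** *Let $v$ be continuous and subharmonic on $\mathbb C/\mathbb Z$, with $0\le v\le B$ on $|\operatorname{Im}z-\eta|\le1$. Suppose $0<r<\frac1{10}$, $m\in\mathbb R$, and $\int|v(y+i\eta)-m|\,dy\le r^2$. Then for $|\eta'-\eta|\le r$ and $t>0$,*
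$$|\{y:|v(y+i\eta')-m|>t\}|\le Ce^{-ct/r},$$
*where $C,c>0$ depend only on $B$.*

*Proof.* Assume $\eta=0$. Let $P$ be the Poisson integral of $|v-m|$ on the upper half-cylinder. On $0<\operatorname{Im}z\le1$, we have $P\le Cr^2/\operatorname{Im}z$, and the maximum principle gives $v-m\le P+(B+1)\operatorname{Im}z$. Thus $v\le m+C_1r$ on $\operatorname{Im}z=4r$. The same holds on $\operatorname{Im}z=-4r$, and hence between these lines. There $W=m+C_1r-v$ is nonnegative and superharmonic.

Every real arc of length $r$ contains a point $y_0$ with $W(y_0)\le W_0:=(C_1+1)r$. Rescale the disc of radius $4r$ about $y_0$ to the unit disc. By the Riesz decomposition, $W$ is a nonnegative harmonic function plus the Green potential of a measure $\mu\ge0$.

Let $\mu_0$ be the restriction of $\mu$ to $|\zeta|<\frac34$. Evaluating at $0$ gives $\|\mu_0\|\le W_0/\log\frac43\le4W_0$. The rest of $W$ is nonnegative and harmonic on $|z|<\frac34$. By Harnack's inequality,
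$$W(z)\le5W_0+\int\log\frac2{|z-\zeta|}\,d\mu_0(\zeta)\qquad(|z|\le\tfrac12).$$
By Jensen's inequality, $e^{W/(8W_0)}$ is at most a constant times an average of functions $|z-\zeta|^{-1/2}$. Its integral over any segment in $|z|\le\frac12$ is therefore bounded.

Undo the scaling. The points $y$ of our arc with $W(y+i\eta')>t$ have measure at most $Cre^{-t/(8W_0)}$. Sum over $O(1/r)$ arcs and use $|v-m|\le W+C_1r$. ∎

The second lemma plays the role of the avalanche principle of [GS]. Fix $\gamma>0$. Call a dyadic interval $I$ *regular* at $(z,\xi,E)$ if
$$u_{I'},u_{I''}\ge\gamma|I|/3,\qquad\delta_I\le\gamma|I|/12 .$$
Let $I=[b-n/2,b+n/2)$ be dyadic, and let $s\le n/2$ be a power of 2. The *$s$-test intervals* of $I$ are
$$[b-s,b+s),\qquad\text{and}\qquad[b-2q,b),\ \ [b,b+2q)\quad(q=s,2s,4s,\dots,n/4).$$
There are at most $2\log_2n$ of them, and their lengths lie in $[2s,n]$.

**Lemma 4.2.** *If $\gamma s\ge2$ and all $s$-test intervals of $I$ are regular, then $\delta_I\le\gamma s$.*

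*Proof.* For $g,h\in SL_2(\mathbb C)$, put $\mathfrak d(g,h)=\|gh^{-1}\|/(\|g\|\|h\|)$. This is symmetric, since inversion preserves the norm.

It also satisfies the triangle inequality. Let $v_1,v_2$ be the most expanded and most contracted orthonormal singular vectors of $p\in SL_2(\mathbb C)$. Then $\|v_1^*h^{-1}\|\le\|ph^{-1}\|/\|p\|$ and $\|gv_2\|\le\|gp^{-1}\|/\|p\|$. Inserting $v_1v_1^*+v_2v_2^*$ between $g$ and $h^{-1}$ gives $\mathfrak d(g,h)\le\mathfrak d(g,p)+\mathfrak d(p,h)$.

Let $g_q=A_{[b,b+q)}$ and $h_q=A_{[b-q,b)}^{-1}$. Then $\mathfrak d(g_q,h_q)=\exp(-\delta_{[b-q,b+q)})$. For a regular $J=[b,b+2q)$,
$$\mathfrak d(g_{2q},g_q)=e^{\delta_J-2u_{J'}}\le e^{-\gamma q},$$
and likewise $\mathfrak d(h_{2q},h_q)\le e^{-\gamma q}$. Hence
$$e^{-\delta_I}\ge\mathfrak d(g_s,h_s)-2\sum_qe^{-\gamma q}\ge e^{-\gamma s/6}-4e^{-\gamma s}\ge e^{-\gamma s}.\qquad∎$$

## 5. Descent in the imaginary part of the phase

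Fix $n_0$ and $\eta_0\in[0,\Theta]$. We use the following positivity hypothesis.

**$\mathrm P(\eta_0,\gamma,N)$:** for every dyadic $I$ with $n_0\le|I|\le N$, every $\xi_k$ and every $E\in\mathcal E$,
$$\sum_{J\text{ block of }I}\bar u_J(\eta_0)\ge\gamma|I| .$$

By Lemma 2.1(a), the same inequality then holds at every $\eta\ge\eta_0$.

Put $\tau(n)=(\log n)^{-4}$, which is summable over powers of 2. Call a dyadic $I$ of length $n$ *$\eta$-good* for $\xi$ if, for **every** $E\in\mathcal E$, there are numbers $c',c''\ge\gamma n/2$ with
$$\int\big(|u_{I'}-c'|+|u_{I''}-c''|+|u_I-c'-c''|\big)(y+i\eta)\,dy\le\tau(n)n. \tag{5.1}$$

Suppose $I$ is $\eta$-good, where $\eta\in[0,\Theta]$, and suppose $\sqrt{\tau(n)}\le r<\frac1{10}$ and $|\eta'-\eta|\le r$. Apply Lemma 4.1 to $u_{I'}/n$, $u_{I''}/n$ and $u_I/n$ with $t=\gamma/36$. For each $E\in\mathcal E$ this gives
$$|\{y:I\text{ is not regular at }y+i\eta'\}|\le Ce^{-c_0/r},\qquad c_0=c_0(B,\gamma)>0. \tag{5.2}$$

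**Proposition 5.1.** *There is $N_1$, independent of $\varphi$, with the following property. Let $I$ be dyadic of length $N\ge N_1$, and assume $\mathrm P(\eta_0,\gamma,N/2)$. Then $I$ is $\eta_0$-good outside a set of $\xi$ of measure at most $\tau(N)$. In particular,*
$$\iint\delta_I(y+i\eta_0)\,dy\,d\xi\le(B+1)\tau(N)N\qquad(E\in\mathcal E). \tag{5.3}$$

*Proof.* **Scales and heights.** Put $t(n)=\log\log n$, $\varepsilon=c_0/7$, $A=\log(3/\kappa)$ and $\beta=\varepsilon/(2A)$. Define $r$, $h$ and $N_0$ by
$$r(n)=\frac\varepsilon{t(n)},\qquad h(n)=\eta_0+\beta\log\frac{t(N)}{t(n)},\qquad t(N_0)=\tfrac12e^{-\Theta/\beta}\,t(N).$$
Thus $\log N_0=(\log N)^{c_1}$ for a constant $c_1>0$, and $N_0$ is large when $N$ is.

Call $(\eta,n)$ *admissible* if $n\in[N_0,N]$ is a power of 2 and $\min(\Theta,h(n))\le\eta\le\Theta$. The pair $(\eta_0,N)$ is admissible.

Suppose $(\eta,n)$ is admissible and $\eta<\Theta$. Put $\eta^+=\min(\Theta,\eta+r(n))$. We claim that
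$$(\eta^+,q)\text{ is admissible for every power of two }q\in[n^{\kappa/3},n]. \tag{5.4}$$
Indeed, $h(n)<\Theta$ gives $t(n)>2t(N_0)$, and $t(q)\ge t(n)-A\ge t(n)/2$. So $q\ge N_0$, and
$$h(q)-h(n)=\beta\log\frac{t(n)}{t(q)}\le\frac{\beta A}{t(q)}\le r(n).$$

Let $\pi_j$ be the supremum of $|\{\xi:I\text{ is not }\eta\text{-good}\}|$ over all $I$ and $\eta$ such that $(\eta,|I|)$ is admissible and $\eta\ge\Theta-jr(N)$. We prove
$$\pi_0\le8N_0^{-\kappa},\qquad\pi_j\le8N_0^{-\kappa}+C(\log N)^6\pi_{j-1}. \tag{5.5}$$

**Reduction to the total cancellation.** Take $I$ and $\eta$ as in the definition of $\pi_j$. Put $n=|I|$ and $\ell=\ell(n/2)\ge n^\kappa/4$. Let $\mathcal D$ consist of $I$ and all intervals of length at least $2\ell$ obtained from it by repeated halving. Put $\Delta=\sum_{J\in\mathcal D}\delta_J$. By telescoping, $u_I+\Delta$ is the sum of $u_J$ over the blocks of $I'$ and $I''$.

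Outside a set of $\xi$ of measure $2/\ell\le8N_0^{-\kappa}$, both halves are typical. Let $c'$ and $c''$ be the sums of $\bar u_J(\eta)$ over their blocks. By hypothesis, $c',c''\ge\gamma n/2$. By (3.1), the integrand in (5.1) is at most $2n/\ell+2\Delta$. So $I$ is $\eta$-good provided that
$$\sup_{E\in\mathcal E}\int\Delta(y+i\eta)\,dy\le\tau(n)n/3. \tag{5.6}$$
If $\eta=\Theta$, Lemma 2.1(b) gives $\Delta\le|\mathcal D|\le n/\ell$, so (5.6) holds. This proves the bound on $\pi_0$.

**The inductive step.** Let $\eta<\Theta$, and choose a power of two $s\in[\sqrt\ell,2\sqrt\ell)$. For $J\in\mathcal D$, let $X_J$ be the set of $\xi$ for which some $s$-test interval of $J$ is not $\eta^+$-good. These test intervals have lengths $q\in[n^{\kappa/3},n]$, and $\eta^+\ge\Theta-(j-1)r(N)$. By (5.4),
$$|X_J|\le C(\log n)\,\pi_{j-1}.$$

Let $\xi\notin X_J$ and $E\in\mathcal E$. Since $\tau(q)\le r(n)^2$, we may use (5.2) with $r=r(n)$. Each test interval is therefore regular at $y+i\eta$ outside a set of $y$ of measure $Ce^{-c_0/r(n)}=C(\log n)^{-7}$. Lemma 4.2 and the trivial bound $\delta_J\le B|J|$ give
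$$\int\delta_J(y+i\eta)\,dy\le\gamma s+C|J|(\log n)^{-6}.$$
Since $\sum_{J\in\mathcal D}|J|\le n\log_2n$, for every $\xi$ we obtain
$$\sup_{E\in\mathcal E}\int\Delta\,dy\le\frac{\gamma sn}\ell+\frac{Cn}{(\log n)^5}+B\sum_{J\in\mathcal D}|J|\,\mathbf 1_{X_J}(\xi).$$
The first two terms total at most $\tau(n)n/6$. The last has integral at most $Cn(\log n)^2\pi_{j-1}$. By Markov's inequality, (5.6) fails on a set of measure at most $C(\log n)^6\pi_{j-1}$. This proves (5.5).

**Conclusion.** Take $j=\lceil\Theta/r(N)\rceil=O(\log\log N)$. For large $N$, (5.5) gives
$$\pi_j\le\exp\big(C(\log\log N)^2-\kappa(\log N)^{c_1}\big)\le\tau(N).$$
Finally, (5.1) implies $\int\delta_I\,dy\le\tau(N)N$ for good $\xi$, and $\delta_I\le BN$ always. This gives (5.3). ∎

## 6. Positivity at every energy

For $k\ge0$, define
$$\Lambda_k(\eta,E)=\inf_\varphi\ \inf_{J\text{ dyadic}}\ \frac1{|J|}\int_{\mathbb T\times\mathbb T^k}u_J(y+i\eta)\,dy\,d\xi .$$
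This is $2\pi D$-Lipschitz in $\eta\ge 0$. In the model of degree $k$, the term $\xi_kn^k$ can be absorbed into $\varphi$. Hence $\bar u_J(\eta)\ge|J|\Lambda_{k-1}(\eta,E)$. It follows that $\Lambda_k\ge\Lambda_{k-1}$, and that
$$\inf_{\mathcal E}\Lambda_{k-1}(\eta,\cdot)\ge\gamma\quad\Longrightarrow\quad\mathrm P(\eta,\gamma,\infty)\text{ holds in degree }k\text{ for every }\varphi. \tag{6.1}$$

As in [K2], we use finite-range independence. If $|J|\le k+1$, the phases in (1.2) for $n\in J$ are independent and uniform. This is because an integer Vandermonde matrix of full row rank defines a surjective homomorphism of tori. By Lemma 2.1(a), for $\eta\geq0$,
$$\iint u_J(y+i\eta)\ge\iint u_J(y)=|J|L_{*,|J|}(E)\ge|J|L_*(E)\qquad(|J|\le k+1). \tag{6.2}$$

**Proposition 6.1.** *For every $\varepsilon>0$ there is $k$ such that $\Lambda_k(0,E)\ge L_*(E)-\varepsilon$ for all $E\in\mathcal E$.*

*Proof.* Let $S(\eta)$ denote this assertion with $\eta\in[0,\Theta]$ in place of $0$. We first show that
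$$\inf_{\mathcal E}\Lambda_{k-1}(\eta,\cdot)>0\text{ for some }k\ge1\quad\Longrightarrow\quad S(\eta). \tag{6.3}$$
By (6.1) and Proposition 5.1, the bound (5.3) holds at height $\eta$ in degree $k$, for all $\varphi$ and all $N\ge N_1$. It then holds in every degree $k'\ge k$ **with the same $N_1$**: absorb the higher monomials into $\varphi$ and integrate over their coefficients.

Choose a power of two $n_1\ge N_1$ with $(B+1)\sum_{q>n_1}\tau(q)\le\varepsilon$, where $q$ runs over powers of 2. Then choose $k'\ge\max(k,n_1)$. Dyadic intervals of length at most $n_1$ satisfy (6.2). A longer one can be halved repeatedly down to length $n_1$, and (5.3) gives $\iint u_J\ge|J|(L_*-\varepsilon)$. This proves (6.3).

Lemma 2.1(b) gives $\Lambda_0(\Theta,\cdot)\ge\log2$, so $S(\Theta)$ holds. Let $\gamma_*=\min_{\mathcal E}L_*>0$. If $S(\eta)$ holds, then $\Lambda_k(\eta,\cdot)\ge\gamma_*/2$ for some $k$. By the Lipschitz bound, $\Lambda_k(\eta',\cdot)\ge\gamma_*/4$ at
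$$\eta'=\max\big(0,\ \eta-\gamma_*/(8\pi D)\big).$$
So $S(\eta')$ holds by (6.3). The step size is fixed, so we reach $S(0)$ in finitely many steps. ∎

## 7. Localization

**Proposition 7.1.** *Assume $\mathrm P(0,\gamma,\infty)$. For almost every $(y,\xi)$ the following holds. If $E$ is in the interior of $\mathcal E$, $H\psi=E\psi$, and $|\psi(n)|=O(1+|n|)$, then*
$$\limsup_{|n|\to\infty}|n|^{-1}\log|\psi(n)|\le-\gamma .$$

By Schnol's theorem [DF], spectrally almost every energy has a nonzero solution with this growth bound. So the proposition implies localization in the interior of $\mathcal E$.

*Proof.* We may take $\psi$ real and nonzero. Put $\Psi_n=(\psi(n),\psi(n-1))$ and $\rho_n=\|\Psi_n\|$, normalized so that $\rho_0=1$.

In the orthonormal frames with first vector $\Psi_n/\rho_n$, the matrix $A_n$ is upper triangular. Its diagonal entries are $(\rho_{n+1}/\rho_n)^{\pm1}$, and its remaining entry has modulus at most $e^B$. Multiplying these matrices gives
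$$\|A_{[a,b)}\|\le\frac{\rho_b}{\rho_a}+\frac{\rho_a}{\rho_b}+e^B\sum_{j=a}^{b-1}\frac{\rho_a\rho_b}{\rho_j\rho_{j+1}}\le C\sum_{j=a}^b\frac{\rho_a\rho_b}{\rho_j^2}. \tag{7.1}$$
A typical interval $[a,b)$ of large length $n$ has a block with $u_J\ge\gamma\ell(n)-1$. Applying (7.1) to that block gives
$$\min_{a\le j\le b}\rho_j\le e^{-\gamma\ell(n)/3}\max_{a\le j\le b}\rho_j. \tag{7.2}$$
Also, for any interval $I\supset[a,b)$,
$$\|(H_I-E)(\psi\mathbf 1_{[a,b)})\|\le\rho_a+\rho_b. \tag{7.3}$$

Let $R$ run over large powers of 2. Let $N$, $M$, $s$ be the least powers of 2 that are at least $R^{1-\kappa/4}$, $(\log R)^{2/\kappa}$, $\sqrt{\log R}$ respectively. Put $\sigma=R^{-\kappa/8}$. For almost every $\xi$ and all large $R$:

* all *grid intervals* $[jN,(j+1)N)\subset[-4R,4R)$ are typical;
* $[-M,0)$ and $[0,M)$ are typical;
* $[-s,s)$ is $0$-good.

This follows from the Borel–Cantelli lemma. The first two conditions fail with probability $O(R^{-\kappa/4})$ and $O((\log R)^{-2})$. For the third, sum the bound of Proposition 5.1 over powers of two $s$.

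**Step 1. Eigenvalues with weight at the origin are not flat.** Let $H_0=H_{[-M,M)}$. Its eigenvalues $E_i$ are simple, hence real-analytic in $(y,\xi)$. Let $v_i$ be real normalized eigenvectors, and put $w_i=v_i(0)^2+v_i(-1)^2$. Call $i$ *central* if $E_i\in\mathcal E$ and $w_i\ge M^{-5}$. For $\xi$ as above and large $R$, we claim
$$|\{y:|\partial_yE_i|\le\sigma\text{ for some central }i\}|\le(\log R)^{-2}. \tag{7.4}$$

Let $P(y,E)=\det(E-H_0(y))$. For $\omega=\pm\sigma$,
$$\det\big[(P_y+\omega P_E)(y,H_0(y))\big]=\prod_iP_E(y,E_i)\,(\omega-\partial_yE_i)$$
is a trigonometric polynomial in $y$ of degree $O(M^2)$. It is not identically zero, because each $E_i$ is simple, analytic and periodic. The zeros of these two polynomials cut $\mathbb T$ into $O(M^2)$ arcs. On each arc, each $|\partial_yE_i|-\sigma$ has constant sign.

Take an arc and an index $i$ such that $|\partial_yE_i|<\sigma$ on the arc and $i$ is central somewhere on it. Fix a value $E^*\in\mathcal E$ of $E_i$ on the arc. Then $|E_i-E^*|\le\sigma$ on the whole arc.

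At a point of the arc where $i$ is central, put $v=(v_i(0),v_i(-1))/\sqrt{w_i}$. Let $A^+=A_{[0,s)}$ and $A^-=A_{[-s,0)}$, evaluated at energy $E^*$. Then
$$\|A^+v\|,\ \|(A^-)^{-1}v\|\le M^{5/2}+se^{Bs}\sigma\le M^3 .$$
Insert $vv^T+v^\perp(v^\perp)^T$ between $A^+$ and $A^-$, and use $\|(A^-)^Tv^\perp\|=\|(A^-)^{-1}v\|$. This gives $\|A^+A^-\|\le M^3(\|A^+\|+\|A^-\|)$, that is,
$$\delta_{[-s,s)}\ge\min(u_{[-s,0)},u_{[0,s)})-\log(2M^3).$$
Since $\log M=O(\log s)$, the interval $[-s,s)$ is not regular at $(y,\xi,E^*)$. By (5.2) with $r=(\log2s)^{-2}$, such $y$ have measure at most $Ce^{-c_0(\log s)^2}$. There are $O(M^3)=s^{O(1)}$ choices of arc and index. This proves (7.4).

**Step 2. The fast variable removes double resonances.** For an integer $m$ with $R\le|m|\le2R$, let $F_j$ be the eigenvalues of $H_m=H_{[m-2N,m+2N)}$. We claim that the set of $(y,\xi)$ for which
$$|\partial_yE_i|>\sigma\quad\text{and}\quad|E_i-F_j|\le R^{-8}\quad\text{for some }m,i,j \tag{7.5}$$
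has measure $O(R^{-2})$.

Fix $m,i,j$, and move along the circle $t\mapsto(y-mt,\ \xi_1+t,\ \xi_2,\dots,\xi_k)$, $t\in\mathbb T$. The phase at site $n$ moves with speed $n-m$. By first-order perturbation theory,
$$\frac{dF_j}{dt}=O(N),\qquad\frac{dE_i}{dt}=-m\,\partial_yE_i+O(M).$$
Since $R\sigma/N\to\infty$, the function $g=E_i-F_j$ satisfies $|g'|\ge1$ wherever $|\partial_yE_i|>\sigma$.

Every solution of $g(t)=w$ is a zero of $\det(H_0\otimes1-1\otimes H_m-w)$. This is a trigonometric polynomial in $t$ of degree $O(R^3)$. It is nonzero at $t=0$ for all but finitely many $w$. Hence
$$|\{t:|g|\le R^{-8},\ |g'|\ge1\}|\le\int_{|w|\le R^{-8}}\#g^{-1}(w)\,dw=O(R^{-5}).$$
Average over the starting point and sum over the $O(R^3)$ choices of $m,i,j$. This proves the claim.

By Borel–Cantelli and Fubini, almost every $(y,\xi)$ avoids the events in (7.4) and (7.5) for all large $R$. Fix such a point, and fix $E$ and $\psi$ as in the statement.

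**Step 3. Distant boxes are nonresonant.** By (7.2) and the growth bound on $\psi$, for large $R$ there are $a\in[-M,0)$ and $b\in(0,M]$ with $\rho_a,\rho_b\le R^{-10}$. Put $\chi=\psi\mathbf 1_{[a,b)}$, so that $\|\chi\|^2=O(M^3)$.

By (7.3), the component of $\chi$ along the $v_i$ with $|E_i-E|>R^{-9}$ has norm at most $2/R$. The remaining component therefore has norm at least $\frac12$ on $\{-1,0\}$. By Cauchy–Schwarz,
$$\sum_{|E_i-E|\le R^{-9}}w_i\ge\frac1{4\|\chi\|^2}.$$
There are at most $2M$ terms, so some central $i$ has $|E_i-E|\le R^{-9}$. Steps 1 and 2 give
$$\operatorname{dist}(E,\operatorname{spec}H_m)\ge R^{-9}\qquad(R\le|m|\le2R). \tag{7.6}$$

**Step 4. The solution is almost monotone.** We claim that, for all large $b$,
$$\rho_n\le n^{10}\rho_b\qquad(n\ge b). \tag{7.7}$$
Let $m$ maximize $\rho_n/n^{10}$ over $n\ge b$. If (7.7) fails, then $m>b$ and $\rho_b<m^{-10}\rho_m$. Choose $R$ with $R\le m<2R$. By maximality, $\rho_n\le2\rho_m$ for $b\le n\le m+2N$.

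The interval $[m,m+2N]$ contains a grid interval with both its endpoints. By (7.2), it contains a point $b'>m$ with $\rho_{b'}\le R^{-10}\rho_m$. There is likewise $a'\in[m-2N,m)$ with $\rho_{a'}\le R^{-10}\rho_m$: take $a'=b$ if $b\ge m-2N$, and otherwise use (7.2) again.

The vector $\psi\mathbf 1_{[a',b')}$ has norm at least $\rho_m$. So (7.3) gives $\operatorname{dist}(E,\operatorname{spec}H_m)\le2R^{-10}$, contradicting (7.6).

**Step 5. Exponential decay.** Let $R\le n<2R$ and $jN\le n<(j+1)N$. Let $J=[a,b)$ be a block of a grid interval in $[N,jN)$. By (7.7), $\rho_l\ge b^{-10}\rho_b$ for $a\le l\le b$. So (7.1) gives
$$\log\rho_b\le\log\rho_a-u_J+C\log R .$$
Sum over all these blocks, using (3.1) and $\mathrm P(0,\gamma,\infty)$:
$$\log\rho_{jN}\le\log\rho_N-\gamma(j-1)N+O\big(R\log R/\ell(N)\big)\le-\gamma n+o(n).$$
One more use of (7.7) gives $\log\rho_n\le-\gamma n+o(n)$. The negative half-line is symmetric. ∎

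## 8. Proofs of the theorems

**Proof of Theorem 2.** Take $\mathcal E=[-3-\|f\|_\infty,\ 3+\|f\|_\infty]$, whose interior contains the spectrum. By Proposition 6.1, there are $k_0$ and $\gamma>0$ with $\Lambda_{k-1}(0,\cdot)\ge\gamma$ on $\mathcal E$ for all $k\ge k_0$. If $|\hat f(D)|>1$, Lemma 2.1(a) gives this with $k_0=1$ and $\gamma=\log|\hat f(D)|$. Now apply (6.1) and Proposition 7.1. ∎

**Proof of Theorem 1.** Take the same $\mathcal E$. We have $L_{d,\alpha}\ge\Lambda_{d-1}(0,\cdot)$, so Proposition 6.1 gives the required lower bound on $\mathcal E$, uniformly in $\alpha$.

For $n\le d$, independence gives $L_{d,\alpha}\le L_n=L_{*,n}$. By Dini's theorem, $L_{*,2^j}\to L_*$ uniformly on $\mathcal E$. This gives the upper bound.

For $E\notin\mathcal E$ and a power of two $n\le d$, Lemma 2.1(b) shows that $L_{d,\alpha}$ and $L_*$ both lie in $[L_{*,n}-1/n,\ L_{*,n}]$, and that both are at least $\log2$.

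So the convergence is uniform on $\mathbb R$, and $\inf_{\mathbb R}L_*>0$. Positivity for large $d$ follows. Localization follows from Theorem 2. ∎

**Proof of Theorem 3.** Let $k=d-1$ and $\varphi_n=\binom nd\alpha$, with a fixed real representative $\alpha$. As a polynomial in $t$, the difference $\varphi_{a+t}-\varphi_t$ equals $(a\alpha/k!)\,t^k$ plus terms of lower degree. The lower terms disappear on averaging. Hence
$$\bar u_{[a,a+\ell)}(0)=w(\xi_k+a\alpha/k!),$$
where $w$ is $\bar u_{[0,\ell)}(0)$ viewed as a function of $\xi_k$. Note that $\int w=\ell L_\ell$.

The function $u_{[0,\ell)}\in[0,B\ell]$ is a monotone function of $\|A_{[0,\ell)}\|_{HS}^2$, which is a trigonometric polynomial in $\xi_k$ of degree $O(\ell^{k+1})$. So $w$ has total variation $O(\ell^{k+2})$.

By the Erdős–Turán inequality [KN, Ch. 2] and the Diophantine condition, $K$ consecutive terms of a progression with step $\ell\alpha/k!$ have discrepancy at most
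$$C\big(Q^{-1}+(Q\ell)^\nu K^{-1}\big)\qquad\text{for every integer }Q\ge1 .$$
Take $Q=\ell^{k+2}$ and $K=n/\ell$, with $\ell=\ell(n)$. If $\kappa$ is small enough, the discrepancy is $O(\ell^{-k-2})$. Koksma's inequality bounds the error of an average by variation times discrepancy. So for every dyadic $I$ of length $n$ and every $\xi_k$,
$$\sum_{J\text{ block of }I}\bar u_J(0)\ge n\big(L_{\ell(n)}(E)-C/\ell(n)\big). \tag{8.1}$$

(a) Let $(\lambda,E)$ range over a compact subset of $(0,\infty)\times\mathbb R$. Then $B$ and $\Theta$ can be chosen uniformly. Fix $\gamma>0$ and take $\mathcal E=\{E\}$.

Let $n$ be a large power of 2, and recall that $L_n$ is nonincreasing along powers of 2. If $L_n\ge2\gamma$, then (8.1) gives $\mathrm P(0,\gamma,n)$ with a uniform $n_0$. So (5.3) gives
$$L_n-L_{2n}\le(B+1)\tau(2n).$$
Take $n$ so large that also $(B+1)\sum_{q>n}\tau(q)\le\gamma$, where $q$ runs over powers of 2. If $L_n\ge3\gamma$, we can iterate the last inequality indefinitely and get $L_n-L\le\gamma$. Otherwise $L_n-L\le3\gamma$, because $L\ge0$.

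Since $\gamma$ is arbitrary, the continuous functions $L_{2^j}$ converge to $L$ uniformly on the compact set. So $L$ is continuous.

(b) Let $\mathcal E$ be a compact interval with rational endpoints, and let $\gamma$ be rational with $0<\gamma<\min_{\mathcal E}L$. By (8.1), $\mathrm P(0,\gamma,\infty)$ holds for large $n_0$. Apply Proposition 7.1 to these countably many pairs $(\mathcal E,\gamma)$. ∎
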